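\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}

\title{Complete monotonicity and Wehrl inequalities for gaussian states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the generalised Wehrl conjecture of Lieb and Solovej for the oscillator representations of the metaplectic and Jacobi groups of every rank, in the stronger form of a pointwise comparison of distribution functions.
\end{abstract}
\maketitle

\section{Introduction}

A number of sharp inequalities assert that no vector in a unitary representation is more concentrated in phase space than a coherent state. The model example concerns the time-frequency shifts $\varphi_z$ of $\varphi_0(x)=\pi^{-n/4}e^{-|x|^2/2}$, and states that
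\begin{equation}\label{lieb}
\int_{\R^{2n}}\Phi(|\langle f,\varphi_z\rangle|^2)\dd z\leq\int_{\R^{2n}}\Phi(|\langle \varphi_0,\varphi_z\rangle|^2)\dd z
\end{equation}
for all unit vectors $f\in L^2(\R^n)$ and all convex $\Phi$ with $\Phi(0)=0$. The case $\Phi(t)=t\log t$ is Wehrl's conjecture, which was proved by Lieb \cite{Lieb} along with the case of powers. The general case is due to Lieb and Solovej \cite{LS14}, who conjecture that highest weight states are extremal in the same sense for a large class of Lie groups and representations; see \cite{LS16}, \cite{LS21}.

For $SU(1,1)$ this was proved by Kulikov \cite{Kul}, using a level set method of Nicola and Tilli \cite{NT}; see also Frank \cite{Frank}. For $SU(N,1)$ it is a consequence of Kalaj's recent work \cite{Kalaj} on the isoperimetric problem in complex hyperbolic space. These arguments use the fact that the relevant level sets are geodesic balls, which is no longer so in higher rank. For noncompact groups of higher rank the results known to us concern $\Phi(t)=t^m$ with $m\in\mathbb{N}$, where one may pass to the $m$th tensor power of the representation; see van Haastrecht and Zhang \cite{HaZ}. For compact groups we refer to \cite{Sugita}, \cite{LS16} and \cite{Zhang}.

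Here we settle the conjecture, in every rank, for the family $\cG_n$ of \emph{all} normalised gaussians
\begin{equation}\label{gauss}
\varphi(x)=c\,e^{-\frac12x\cdot Zx+b\cdot x};\qquad Z=Z^T\in\C^{n\times n},\quad \operatorname{Re}Z>0,\quad b\in\C^n,
\end{equation}
taken modulo phase, and also for its centred subfamily $b=0$. These are the coherent states of the oscillator representations of the Jacobi group and of the metaplectic group respectively. Neither representation is square integrable, so there is no finite Wehrl entropy to minimise. On the other hand, the absence of an $L^1$ normalisation leaves room for a statement stronger than \eqref{lieb}. We shall prove that
\begin{equation}\label{main}
\big|\{\varphi\in\cG_n:|\langle f,\varphi\rangle|^2>\lambda\}\big|\leq\big|\{\varphi\in\cG_n:|\langle \varphi_0,\varphi\rangle|^2>\lambda\}\big|
\end{equation}
for \emph{every} $\lambda\in(0,1)$, with strict inequality unless $f$ is itself in $\cG_n$. Here $|\cdot|$ is the invariant measure. Thus the analogue of \eqref{lieb} holds for all nondecreasing $\Phi$. In particular we obtain the best constant and all extremisers in the pure-norm Strichartz estimates for the metaplectic representation of Cauli, Nicola and Tabacco \cite{CNT}.

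No isoperimetry is involved. We show that the deficit in the inequality for $\Phi(t)=t^m$, multiplied by a simple rational factor, is a \emph{completely monotone} function of the real exponent $m$. Inequality \eqref{main} then follows on inverting a Mellin transform. The complete monotonicity comes from an exact identity which removes one variable at a time.

\emph{Organisation.} In Section \ref{s2} we state the results and deduce them from this identity. The identity is proved in Section \ref{s3} by means of a formula of Cauchy--Fantappi\`e type. Section \ref{s4} contains the application to Strichartz estimates.

\section{Monotonicity and sharp Wehrl inequalities for gaussian states}\label{s2}

We treat the two families together, using a parameter $\eps\in\{0,1\}$. If $\eps=0$, then $G_n$ is the group of unitary operators on $L^2(\R^n)$ generated by the metaplectic operators and the unimodular scalars. If $\eps=1$, we also include the translations and modulations. From now on $\cG_n$ is the orbit of $\varphi_0$ under $G_n$, modulo phase. It consists of the functions \eqref{gauss}, with $b=0$ when $\eps=0$, and it carries an invariant Radon measure $\mathrm{d}\varphi$, unique up to a constant factor.

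A \emph{state} is a positive operator $\gamma$ on $L^2(\R^n)$ of trace one. We call it \emph{coherent} if it is the projection onto an element of $\cG_n$, and we write $\gamma_0$ for the projection onto $\varphi_0$. The Husimi function of $\gamma$ and its distribution function are
\[
u_\gamma(\varphi)=\langle\gamma\varphi,\varphi\rangle,\qquad \mu_\gamma(\lambda)=|\{\varphi\in\cG_n:u_\gamma(\varphi)>\lambda\}|.
\]
We abbreviate these to $u_0$ and $\mu_0$ when $\gamma=\gamma_0$. Throughout, $m$ is real and
\[
s=m-\eps,\qquad d_n(m)=m^{\eps n}\prod_{1\leq i\leq j\leq n}(s-i-j).
\]
The measure $\mathrm{d}\varphi$ is normalised so that
\begin{equation}\label{hua}
\int_{\cG_n}u_0^m\dd\varphi=\frac{1}{d_n(m)}\qquad\text{for all }m>2n+\eps.
\end{equation}
That this is possible amounts to a classical integral of Hua \cite{Hua}, and it will also follow from our proof.

\begin{theorem}\label{t:cm}
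Let $n\geq1$ and let $\gamma$ be a state. Then the function
\[
Q_\gamma(m)=\frac{s-2}{s(s-1)}\bigg(\frac1{d_n(m)}-\int_{\cG_n}u_\gamma^m\dd\varphi\bigg)
\]
is completely monotone on $(2n+\eps,\infty)$; that is, $(-1)^kQ_\gamma^{(k)}\geq0$ there for every $k\geq0$.
\end{theorem}

The case $k=0$ is the sharp Wehrl inequality for real powers. Using all $k$ we obtain our main result.

\begin{theorem}\label{t:dist}
If the state $\gamma$ is not coherent, then $\mu_\gamma(\lambda)<\mu_0(\lambda)$ for every $\lambda\in(0,1)$.
\end{theorem}

Of course $\mu_\gamma=\mu_0$ if $\gamma$ is coherent. By \eqref{hua},
\begin{equation}\label{mu0}
\int_0^1\lambda^{m-1}\mu_0(\lambda)\dd\lambda=\frac{1}{m\,d_n(m)},
\end{equation}
so $\mu_0$ is a polynomial in $\lambda^{-1}$ and $\log\lambda$ which may be found by partial fractions. It decreases continuously from $\infty$ to $0$. For example, if $n=\eps=1$ then $\mu_0(\lambda)=\frac19(\lambda^{-3}-1)+\frac13\log\lambda$.

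\begin{corollary}\label{c:wehrl}
Let $\gamma$ be a state.
\begin{enumerate}
\item If $\Phi:[0,1]\to[0,\infty)$ is continuous and nondecreasing with $\Phi(0)=0$, then
\[
\int_{\cG_n}\Phi(u_\gamma)\dd\varphi\leq\int_{\cG_n}\Phi(u_0)\dd\varphi.
\]
If the right-hand side is finite and nonzero, equality holds if and only if $\gamma$ is coherent.
\item If $\Omega\subset\cG_n$ has finite positive measure and $\Omega^*$ is the superlevel set of $u_0$ of the same measure, then $\int_\Omega u_\gamma\leq\int_{\Omega^*}u_0$. The inequality is strict if $\gamma$ is not coherent.
\end{enumerate}
\end{corollary}

Part (1) contains the Lieb--Solovej inequality for every continuous convex $\Phi$ with $\Phi(0)=0$ and $\Phi(u_0)\in L^1$. Indeed, since $u_0\notin L^1$, such a $\Phi$ has $\Phi'(0)=0$ and so is nondecreasing. Part (2) is the analogue of the Faber--Krahn inequality of \cite{NT}. When $n=1$, $\eps=0$ and $\gamma$ has rank one, the bound $\mu_\gamma\leq\mu_0$ also follows by combining an inequality of Burbea \cite{Burbea} with Kulikov's weak-type estimate for Hardy spaces \cite{Kul}. We are not aware of an earlier proof when $n\geq2$ or $\eps=1$.

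\begin{proof}[Proof of Theorem \ref{t:cm}]
We prove the theorem and \eqref{hua} together by induction on $n$. For $n=0$ we take $\cG_0$ to be a point of mass one, so that $d_0=1$ and $Q_\gamma=0$.

Let $a_j=(x_j+\partial_j)/\sqrt2$ and $D=2n+\eps$. Let $T_1,\dots,T_D$ be the operators $a_1,\dots,a_n,a_1^*,\dots,a_n^*$, followed by the identity if $\eps=1$, and let $V$ be their complex span. We identify $V$ with $\C^D$ by writing
\[
A=\sum_{j=1}^Dy_jT_j=v\cdot a+w\cdot a^*+\zeta,
\]
where $\zeta=0$ if $\eps=0$, and we let $\mathrm{d}A$ be Lebesgue measure divided by $\pi^D$. Put
\[
\omega(A)=[A,A^*]=|v|^2-|w|^2,\qquad X=\{\omega=1\},\qquad \mathrm{d}\sigma=\delta(1-\omega)\dd A.
\]
We use the following standard facts (see \cite{Folland}). Conjugation by an element of $G_n$ acts on $V$ with determinant one and preserves $\omega$. Any $b_1,\dots,b_n\in V$ with $[b_i,b_j]=0$ and $[b_i,b_j^*]=\delta_{ij}$ are of the form $b_j=Ua_jU^*$ for some $U\in G_n$. Finally, every $A\in X$ belongs to such a system.

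Given $A\in X$, choose $U\in G_n$ with $A=Ua_nU^*$ and define
\[
\iota_Ag=U\big(g\otimes\pi^{-1/4}e^{-x_n^2/2}\big),\qquad g\in L^2(\R^{n-1}).
\]
This is an isometry onto $\ker A$ which maps $\cG_{n-1}$ into $\cG_n$. A different choice of $U$ changes it by an element of $G_{n-1}$. We set
\[
\rho(A)=\tr(\iota_A^*\gamma\iota_A),\qquad \gamma_A=\rho(A)^{-1}\iota_A^*\gamma\iota_A,
\]
where $\gamma_A$ is taken to be coherent if $\rho(A)=0$. Then $u_\gamma(\iota_A\varphi)=\rho(A)u_{\gamma_A}(\varphi)$. With $c_n=(n-1)!/2$, the formula
\begin{equation}\label{rec}
\int_{\cG_n}F\dd\varphi=c_n\int_X\int_{\cG_{n-1}}F(\iota_A\varphi)\dd\varphi\dd\sigma(A)
\end{equation}
defines an invariant measure on $\cG_n$. We shall see that it satisfies \eqref{hua}. As $u_0$ is continuous and positive, it is then locally finite, and so it is the required measure.

Let $\cH$ be the space of finite linear combinations of Hermite functions. We call $\gamma$ \emph{regular} if it has finite rank and its range lies in $\cH$. The following identity is proved in Section \ref{s3}.

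\begin{lemma}\label{l:id}
Let $\gamma$ be regular. Then $\rho$ extends to a continuous function from $\{\omega\leq1\}$ to $[0,1]$. There are nonnegative functions $\Delta$ on $\{\omega<1\}$ and $e_0=1,e_1,\dots,e_{n-1}$ on $X$, independent of $m$, such that for all $s>2n$
\begin{equation}\label{id}
\frac{1}{m^\eps s(s-1)\cdots(s-2n+1)}=I(m)+\sum_{k=0}^{n-1}\beta_k(s)I_k(m),
\end{equation}
where
\[
I(m)=\int_{\omega<1}\rho^{s-2n}\Delta\dd A,\qquad I_k(m)=\int_X\rho^me_{n-1-k}\dd\sigma
\]
and
\[
\beta_k(s)=\frac{k!}{2}\,(s-2n)\prod_{i=k+1}^{2k+2}\frac1{s-2n+i}.
\]
If $\gamma=\gamma_0$, then $\Delta$ and $e_1,\dots,e_{n-1}$ vanish identically.
\end{lemma}

Observe that $c_n/\beta_{n-1}=s(s-1)\cdots(s-n)/(s-2n)$ and that $d_n/d_{n-1}=m^\eps(s-n-1)\cdots(s-2n)$. Multiplying \eqref{id} by $c_n/\beta_{n-1}$ therefore gives
\begin{equation}\label{id2}
\frac{d_{n-1}}{d_n}-c_n\int_X\rho^m\dd\sigma=\frac{s(s-1)\cdots(s-n)}{s-2n}\bigg(I+\sum_{k=0}^{n-2}\beta_kI_k\bigg).
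\end{equation}
If $\gamma=\gamma_0$, the right-hand side vanishes. In this case every $\gamma_A$ is coherent, since integrating a gaussian in one of its variables produces a gaussian. Hence \eqref{hua} follows from \eqref{rec} and the inductive hypothesis.

For any regular $\gamma$, \eqref{rec} and \eqref{id2} yield
\begin{equation}\label{Qrec}
Q_\gamma=c_n\int_X\rho^mQ_{\gamma_A}\dd\sigma+\frac{\prod_{j=2}^n(s-j)}{d_{n-1}(m)}\bigg(\frac{s-2}{s-2n}\,I+\sum_{k=0}^{n-2}\frac{(s-2)\beta_k}{s-2n}\,I_k\bigg).
\end{equation}
Complete monotonicity is preserved by sums, products, convergent integrals against positive measures and pointwise limits; see \cite[Chapter 1]{SSV}. So it suffices to examine each factor in \eqref{Qrec} on the range $s>2n$.

The functions $\rho^m$, $I$ and $I_k$ are completely monotone because $0\leq\rho\leq1$, and $Q_{\gamma_A}$ is so by induction. The factors of $d_{n-1}$ with $i=1$ cancel the product $\prod_{j=2}^n(s-j)$, leaving a product of functions $1/(s-c)$ with $c\leq2n$. These are completely monotone, and so is
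\[
\frac{s-2}{s-c}=1+\frac{c-2}{s-c}\qquad\text{for }2\leq c\leq2n.
\]
This deals with the coefficient of $I$. For $k\leq n-2$, the coefficient of $I_k$ is a positive multiple of $(s-2)\prod_c(s-c)^{-1}$, where $c$ runs over the integers from $2n-2k-2\geq2$ to $2n-k-1$. It too is completely monotone. This proves the theorem for regular states.

Regular states are dense among all states in the trace norm. By Fatou's lemma, $\|u_\gamma\|_m\leq d_n(m)^{-1/m}\tr\gamma$ for every positive trace class operator $\gamma$. Since $|u_\gamma-u_{\gamma'}|\leq u_{|\gamma-\gamma'|}$, it follows that $Q_\gamma(m)$ is continuous in $\gamma$ for each $m$. The general case follows by taking pointwise limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dist}]
By Bernstein's theorem \cite[Theorem 1.4]{SSV}, a completely monotone function is the Laplace transform of a positive measure on $[0,\infty)$. Thus $Q_\gamma(m)=\int_{(0,1]}t^m\dd\kappa(t)$ for some positive measure $\kappa$. By the layer cake formula,
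\[
\int_0^1\lambda^m\big(\mu_0(\lambda)-\mu_\gamma(\lambda)\big)\frac{\mathrm{d}\lambda}{\lambda}=\frac{s(s-1)}{m(s-2)}\,Q_\gamma(m).
\]
The rational factor on the right is $1+\frac1{m-2}$ if $\eps=0$, and $1+\frac{2}{m(m-3)}$ if $\eps=1$. It therefore equals $1+\int_0^1\lambda^{m-1}K(\lambda)\dd\lambda$, where
\[
K(\lambda)=\lambda^{-2}\quad(\eps=0),\qquad K(\lambda)=\tfrac23(\lambda^{-3}-1)\quad(\eps=1).
\]
In both cases $K$ is positive and decreasing on $(0,1)$. By uniqueness for the Mellin transform,
\begin{equation}\label{inv}
(\mu_0-\mu_\gamma)\frac{\mathrm{d}\lambda}{\lambda}=\mathrm{d}\kappa+F\,\frac{\mathrm{d}\lambda}{\lambda},\qquad F(\lambda)=\int_{(\lambda,1]}K(\lambda/t)\dd\kappa(t),
\end{equation}
as measures on $(0,1]$. Hence $\mu_0-\mu_\gamma\geq F$ almost everywhere. Distribution functions are right-continuous and $F$ is nonincreasing, so
\[
\mu_0(\lambda)-\mu_\gamma(\lambda)\geq F(\lambda')\qquad\text{whenever }0<\lambda<\lambda'<1.
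\]

It remains to show that $F>0$ on $(0,1)$. If $\sup u_\gamma=1$, then $\gamma$ is the projection onto an $L^2$ limit of elements of $\cG_n$. Such a limit lies in $\cG_n$, because gaussians which leave every compact subset of $\cG_n$ tend weakly to zero. As $\gamma$ is not coherent, we conclude that $\sup u_\gamma<1$. Thus $\mu_\gamma=0<\mu_0$ on some interval $(\lambda_0,1)$. By \eqref{inv}, this forces $\kappa((\lambda,1])>0$ for every $\lambda<1$, and so $F>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:wehrl}]
Part (1) follows from $\int\Phi(u_\gamma)\dd\varphi=\int_0^1\mu_\gamma\dd\Phi$. For part (2) we write
\[
\int_\Omega u_\gamma\leq\int_0^1\min\{|\Omega|,\mu_\gamma(\lambda)\}\dd\lambda\leq\int_0^1\min\{|\Omega|,\mu_0(\lambda)\}\dd\lambda=\int_{\Omega^*}u_0.
\]
If $\gamma$ is not coherent, the second inequality is strict because $\mu_\gamma<\mu_0<|\Omega|$ near $\lambda=1$.
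\end{proof}

\section{The one-variable identity by Cauchy--Fantappi\`e methods}\label{s3}

In this section we prove Lemma \ref{l:id}. We fix a regular state $\gamma$ and write $\langle Y\rangle=\tr(\gamma Y)$. Products involving the unbounded operators in $V$ are understood as forms on $\cH$, which is invariant under $V$. We write $\partial_j=\partial/\partial y_j$ and $\bar\partial_j=\partial/\partial\bar y_j$ for the derivatives on $V=\C^D$. The determinant of a sesquilinear form $M$ on $V$, conjugate-linear in its first argument, means $\det(M(T_i,T_j))$.

\subsection{Extending the projections}
We first join the projections onto $\ker A$, $A\in X$, to the identity operator at $A=0$. For this we use the normally ordered exponential of $-A^*A$, familiar from quantum optics \cite{CG}. For $\omega(A)<2$ it is the bounded self-adjoint operator
\begin{equation}\label{E}
E=E(A)=\frac1\pi\int_\C e^{-(1-\omega/2)|z|^2}e^{zA^*-\bar zA}\dd z,
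\end{equation}
where $\mathrm{d}z$ is area measure. Note that $e^{zA^*-\bar zA}$ is unitary, and that $UE(A)U^*=E(UAU^*)$ for $U\in G_n$.

\begin{lemma}\label{l:E}
For $f,g\in\cH$ the function $\langle E(A)f,g\rangle$ is real analytic on $\{\omega<2\}$, and tends to zero as $A\to\infty$ in $\{\omega\leq3/2\}$. We have
\begin{equation}\label{series}
E=\sum_{k\geq0}\frac{(-1)^k}{k!}(A^*)^kA^k
\end{equation}
near $A=0$, and
\begin{equation}\label{comm}
AE=(1-\omega)EA
\end{equation}
throughout $\{\omega<2\}$. Moreover $0\leq E\leq1$ if $\omega\leq1$, and $E$ is the orthogonal projection onto $\ker A$ if $\omega=1$.
\end{lemma}

\begin{proof}
Let $\xi=z\bar w'-\bar zw\in\C^n$, where $w'=v$; that is, $\xi=z\bar v-\bar zw$. Then $zA^*-\bar zA=\xi\cdot a^*-\bar\xi\cdot a+z\bar\zeta-\bar z\zeta$, and so
\[
\langle e^{zA^*-\bar zA}f,g\rangle=P(\xi,\bar\xi)\,e^{-|\xi|^2/2}\,e^{z\bar\zeta-\bar z\zeta}
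\]
for a polynomial $P$ depending only on $f$ and $g$. Thus \eqref{E} gives a convergent gaussian integral depending analytically on $A$.

As a real quadratic form in $z$, the expression $|\xi|^2$ is nonnegative and has an eigenvalue at least $|v|^2+|w|^2$. On $\{\omega\leq3/2\}$ the integral is therefore $O((1+|v|^2+|w|^2)^{-1/2})$, uniformly in $\zeta$. For bounded $(v,w)$ it tends to zero uniformly as $\zeta\to\infty$, by the Riemann--Lebesgue lemma applied to a compact subset of $L^1(\C)$.

Writing $e^{\omega|z|^2/2}e^{zA^*-\bar zA}=e^{zA^*}e^{-\bar zA}$ and integrating term by term for small $A$ gives \eqref{series}. Since $[A,(A^*)^k]=k\omega(A^*)^{k-1}$, we obtain \eqref{comm} near the origin. It extends to the star-shaped set $\{\omega<2\}$ by analyticity.

If $0<\omega\leq1$, then $A$ is conjugate under $G_n$ to $\sqrt\omega\,a_n$. If $\omega<0$, it is conjugate to $\sqrt{-\omega}\,a_n^*$. With $N=a_n^*a_n$, the series \eqref{series} and analytic continuation give
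\[
E(\sqrt\omega\,a_n)=(1-\omega)^N,\qquad E(\sqrt{-\omega}\,a_n^*)=(1-\omega)^{-N-1}.
\]
This proves the last assertion, the case $\omega=0$ following by continuity.
\end{proof}

We may thus extend $\rho$ to $\{\omega<2\}$ by setting $\rho(A)=\langle E(A)\rangle$. On the same set we define
\[
\theta_j(A)=2\int_0^1\langle A^*E(rA)T_j\rangle\,r\dd r,\qquad j=1,\dots,D.
\]

\begin{lemma}\label{l:B}
We have $\sum_jy_j\theta_j=1-\rho$ and $\bar\partial_i\theta_j=B(T_i,T_j)$, where
\begin{equation}\label{B}
B(S,T)=\langle S^*ET\rangle-\tfrac12[A^*,S^*]\,\langle EAT\rangle,\qquad S,T\in V.
\end{equation}
If $\omega<1$, then
\begin{equation}\label{gram}
\det B=\frac{2-\omega}{2-2\omega}\,\det\big(\langle T_i^*ET_j\rangle\big)\geq0,
\end{equation}
and this vanishes if $\gamma=\gamma_0$.
\end{lemma}

\begin{proof}
By analyticity it is enough to check the first two identities near the origin. There
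\[
\theta_j=\sum_{k\geq0}\frac{(-1)^k}{(k+1)!}\big\langle(A^*)^{k+1}A^kT_j\big\rangle,
\]
and the first is immediate. For the second we use $\bar\partial_iA=0$ and $\bar\partial_iA^*=T_i^*$. Since $[A^*,T_i^*]$ is a scalar,
\[
\bar\partial_i(A^*)^{k+1}=(k+1)T_i^*(A^*)^k+\tfrac12k(k+1)[A^*,T_i^*](A^*)^{k-1},
\]
and summing in $k$ gives \eqref{B}.

If $\omega<1$, then \eqref{comm} shows that $B(S,T)=\langle(LS)^*ET\rangle$, where
\[
LS=S-\frac{[S,A]}{2(1-\omega)}\,A^*.
\]
The map $L$ is a rank one perturbation of the identity on $V$, with determinant $1+\omega/(2-2\omega)$. This gives the equality in \eqref{gram}. The last determinant there is a Gram determinant, since $E\geq0$. If $\gamma=\gamma_0$, its first column vanishes because $a_1\varphi_0=0$.
\end{proof}

\subsection{An integral formula}
The next lemma is a weighted Cauchy--Fantappi\`e formula, of the type introduced by Berndtsson and Andersson \cite{BA}, applied to the constant function. We include a proof.

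\begin{lemma}\label{l:CF}
Let $\Omega\subset\C^D$ be an open set containing $0$, and let $\eta:\Omega\to\C^D$ be smooth. Suppose that $h=\sum_jy_j\eta_j$ is real-valued and that $\{h\leq c\}$ is a compact subset of $\Omega$ for some $c>0$. If $\chi\in C^\infty(\R)$ vanishes on $[c,\infty)$, then
\[
\frac1{\pi^D}\int_\Omega\chi(h)\det(\bar\partial_i\eta_j)\dd y=\int_0^\infty\chi(t)\frac{t^{D-1}}{(D-1)!}\dd t.
\]
\end{lemma}

\begin{proof}
For $t\geq0$ let $h_t=h+t|y|^2$ and $M_{ij}=\bar\partial_i(\eta_j+t\bar y_j)$, and let $C_{ij}$ be the cofactors of $M$. Since the $\bar\partial_i$ commute, we have Piola's identity $\sum_i\bar\partial_iC_{ij}=0$. Also $\bar\partial_ih_t=\sum_kM_{ik}y_k$, so that $\sum_iC_{ij}\bar\partial_ih_t=y_j\det M$. Consequently
\[
\frac{\partial}{\partial t}\big(\chi(h_t)\det M\big)=\chi'(h_t)|y|^2\det M+\chi(h_t)\sum_iC_{ii}=\sum_{i,j}\bar\partial_i\big(\chi(h_t)C_{ij}\bar y_j\big).
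\]
As $h_t\geq h$, all of these functions are supported in the compact set $\{h\leq c\}$. Hence $\int_\Omega\chi(h_t)\det M\dd y$ does not depend on $t$.

After the substitution $y=x/\sqrt t$ the integrand becomes
\[
\chi\big(h(x/\sqrt t)+|x|^2\big)\det\big(\delta_{ij}+t^{-1}(\bar\partial_i\eta_j)(x/\sqrt t)\big).
\]
For $t\geq1$ this is uniformly bounded and vanishes when $|x|^2\geq c-\min h$. It converges pointwise to $\chi(|x|^2)$ as $t\to\infty$. The lemma follows by dominated convergence and polar coordinates.
\end{proof}

\subsection{The boundary term}
The determinant in \eqref{gram} is known to be nonnegative only on $\{\omega<1\}$. We shall therefore modify $\theta$ so as to cut the integral off at $X$, and compute the resulting boundary term.

\begin{proof}[Proof of Lemma \ref{l:id}]
Let $\psi\in C^\infty(\R)$ vanish on $(-\infty,c]$ for some $c\in(0,1)$. For $0<\delta<1/2$ choose a smooth nondecreasing function $\tau_\delta$ equal to $0$ on $(-\infty,1]$ and to $4$ on $[1+\delta,\infty)$. On $\Omega=\{\omega<3/2\}$ put
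\[
\eta_j=\theta_j+\tau_\delta(\omega)\,\partial_j\omega,\qquad\text{so that}\qquad 1-h=\rho-\omega\tau_\delta(\omega).
\]
By \eqref{E} we have $\rho\leq4$ on $\Omega$. Hence $\{h\leq1-c\}$ is a closed subset of $\{\rho\geq c,\ \omega\leq1+\delta\}$, which is compact by Lemma \ref{l:E}. So Lemma \ref{l:CF} applies with $\chi(t)=\psi(1-t)$.

Let $J(S,T)=[T,S^*]$, so that $\bar\partial_i\partial_j\omega=J(T_i,T_j)$. For a form $M$ on $V$ let $\det'M$ be the coefficient of $t$ in the affine function $\det(M(T_i,T_j)+t\,\bar\partial_i\omega\,\partial_j\omega)$. Then
\[
\det(\bar\partial_i\eta_j)=\det(B+\tau_\delta J)+\tau_\delta'\,{\det}'(B+\tau_\delta J).
\]
Now let $\delta\to0$. The first term contributes $O(\delta)$ to the integral over the shell $1<\omega<1+\delta$. In the second we use the coarea formula and the substitution $\tau=\tau_\delta(\omega)$. By uniform continuity on compact sets we obtain
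\begin{multline}\label{lim}
\int_{\omega<1}\psi(\rho)\det B\dd A+\int_X\int_0^{\rho}\psi(\rho-\tau)\,{\det}'(B+\tau J)\dd\tau\dd\sigma\\
=\int_0^1\psi(1-t)\frac{t^{D-1}}{(D-1)!}\dd t.
\end{multline}

To compute the second integrand, fix $A\in X$ with $\rho=\rho(A)>0$, and let
\[
V_A=\{T\in V:[T,A]=[T,A^*]=0\}.
\]
The projection $E$ commutes with $V_A$, and $\langle Y\rangle_A=\rho^{-1}\langle EYE\rangle$ is the expectation in a state with finite second moments. By Williamson's theorem \cite{Wil}, a positive definite form on a real symplectic space is diagonal in some symplectic basis, with equal entries on each conjugate pair. We apply this to the second moments of the self-adjoint elements of $V_A$, after subtracting their means if $\eps=1$. It provides $b_1,\dots,b_{n-1}\in V_A$ satisfying the canonical commutation relations, together with numbers $\nu_i\geq0$, such that
\[
\langle b_ib_j\rangle_A=0,\qquad\langle b_i^*b_j\rangle_A=\nu_i\delta_{ij},
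\]
and such that $\langle b_i\rangle_A=0$ if $\eps=1$. The $\nu_i$ are determined up to order, and they vanish when $\gamma_A$ is coherent.

The operators $A,A^*,b_i,b_i^*$, together with $1$ if $\eps=1$, form a basis of $V$. Up to order it is the image of the original basis under a conjugation from $G_n$, so we may compute determinants in it. The functional $\partial\omega$ is $T\mapsto[T,A^*]$, which equals $1$ on $A$ and vanishes on the other basis vectors. Therefore $\det'$ is the determinant of the restriction to $\C A^*\oplus V_A$.

Since $EA^*=0$ and $EAA^*=E$, formula \eqref{B} gives
\[
(B+\rho\tau J)(S,A^*)=\rho\,(\tau-\tfrac12)\,[A^*,S^*].
\]
This equals $\rho(\frac12-\tau)$ for $S=A^*$ and vanishes for $S\in V_A$, so the restriction is block triangular. For $S,T\in V_A$ we have
\[
(B+\rho\tau J)(S,T)=\rho\big(\langle S^*T\rangle_A+\tau[T,S^*]\big).
\]
This block is diagonal. Its entries are $\rho(\nu_i+\tau)$ at $b_i$, $\rho(\nu_i+1-\tau)$ at $b_i^*$, and $\rho$ at $1$. Hence
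\[
{\det}'(B+\rho\tau J)=\rho^{D-1}(\tfrac12-\tau)\,\Pi(\tau),\qquad \Pi(\tau)=\prod_{i=1}^{n-1}\big(\nu_i(\nu_i+1)+\tau(1-\tau)\big).
\]
Since $\Pi(\tau)=\Pi(1-\tau)$, the inner integral in \eqref{lim} is
\begin{multline}\label{inner}
\rho^D\int_0^1\psi(\rho(1-\tau))(\tfrac12-\tau)\Pi(\tau)\dd\tau\\
=\rho^D\int_0^{1/2}\big(\psi(\rho(1-\tau))-\psi(\rho\tau)\big)(\tfrac12-\tau)\Pi(\tau)\dd\tau.
\end{multline}

Let $\alpha=s-2n=m-D>0$. We let $\psi$ run through a sequence of admissible functions whose derivatives are nonnegative and increase to $\alpha t^{\alpha-1}$ on $(0,\infty)$. By \eqref{gram} and the second expression in \eqref{inner}, monotone convergence applies to each term of \eqref{lim}. Thus \eqref{lim} holds for $\psi(t)=t^\alpha$, and its right-hand side is then
\[
\frac{1}{m(m-1)\cdots(m-D+1)}=\frac{1}{m^\eps s(s-1)\cdots(s-2n+1)}.
\]

Finally, let $\Delta=\det B$, and let $e_l$ be the $l$th elementary symmetric function of the numbers $\nu_i(\nu_i+1)$, taking $\nu_i=0$ where $\rho=0$. Then $\Pi(\tau)=\sum_ke_{n-1-k}\tau^k(1-\tau)^k$, and
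\[
\int_0^1(\tfrac12-\tau)\tau^k(1-\tau)^{\alpha+k}\dd\tau=\frac{k!}{(\alpha+k+1)\cdots(\alpha+2k+1)}\Big(\frac12-\frac{k+1}{\alpha+2k+2}\Big)=\beta_k(s).
\]
This proves \eqref{id}. If $\gamma=\gamma_0$, then $\Delta=0$ by Lemma \ref{l:B}, and all the $\nu_i$ vanish because every $\gamma_A$ is coherent.
\end{proof}

\section{Remarks on the Strichartz estimates for the metaplectic representation}\label{s4}

The Schr\"odinger propagator is a one-parameter subgroup of the metaplectic group $Mp(n,\R)$. Cauli, Nicola and Tabacco \cite{CNT} proved Strichartz estimates in which the whole group plays the role of time. In the pure-norm case these read
\begin{equation}\label{cnt}
\int_{Mp(n,\R)}\|Sf\|_{M^p}^p\dd S\leq C\|f\|_{L^2(\R^n)}^p
\end{equation}
for $p\geq8n+2$, with an unspecified constant. Here we use the gaussian window in the modulation space norm, so that $\|f\|_{M^p}^p=\int_{\R^{2n}}|\langle f,\varphi_z\rangle|^p\dd z$.

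Take $\eps=1$. The map $(S,z)\mapsto S^{-1}\varphi_z$ carries $\mathrm{d}S\dd z$ to an invariant measure on $\cG_n$, and we normalise the Haar measure $\mathrm{d}S$ so that this is $\mathrm{d}\varphi$. The left-hand side of \eqref{cnt} is then $\int_{\cG_n}|\langle f,\varphi\rangle|^p\dd\varphi$, and Corollary \ref{c:wehrl} gives the following.

\begin{corollary}
For every real $p>4n+2$, the best constant in \eqref{cnt} is
\[
C=\Big(\frac2p\Big)^n\prod_{1\leq i\leq j\leq n}\frac{2}{p-2(1+i+j)},
\]
and the extremisers are precisely the gaussians \eqref{gauss}.
\end{corollary}

For $p\leq4n+2$ the integral diverges for gaussians, by \eqref{hua}. Theorem \ref{t:dist} still gives a sharp weak-type bound at the endpoint, for either value of $\eps$. Indeed $m_0=2n+\eps$ is a simple root of $m\,d_n(m)$, and all the other roots are real and smaller. So the right-hand side of \eqref{mu0} is $(m-m_0)^{-1}$ times the Mellin transform of a positive measure. It follows that $\lambda^{m_0}\mu_0(\lambda)$ increases to the residue at $m_0$ as $\lambda\downarrow0$, and hence
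\begin{equation}\label{weak}
\sup_{0<\lambda<1}\lambda^{m_0}\mu_\gamma(\lambda)\leq\frac{1}{m_0\,d_n'(m_0)},
\end{equation}
with equality for coherent states.

When $n=\eps=1$, this endpoint bound contains a known sharp inequality. In this case $\cG_1$ consists of the functions
\[
\varphi=e^{-it\partial^2/2}\big((\pi b)^{-1/4}e^{-(\cdot-x)^2/2b}e^{i\xi\cdot}\big),\qquad \mathrm{d}\varphi=\frac{\mathrm{d}t\dd b\dd x\dd\xi}{16\pi^2b^2}.
\]
Let $\gamma$ be the projection onto a Schwartz function $f$ of norm one, and let $U(t)=e^{it\partial^2/2}f$. If $b=\lambda^2r$ and $\xi=\eta/\sqrt b$, then $\lambda^{-1}u_\gamma(\varphi)$ tends to $\sqrt{4\pi r}\,e^{-\eta^2}|U(t,x)|^2$ as $\lambda\to0$. Fatou's lemma and \eqref{weak} give
\[
3^{-3/2}\int_{\R^2}|U|^6\dd x\dd t\leq\liminf_{\lambda\to0}\lambda^3\mu_\gamma(\lambda)\leq\frac19,
\]
which is the sharp one-dimensional Strichartz inequality of Foschi \cite{Foschi} and Hundertmark--Zharnitsky \cite{HZ}. In higher dimensions the classical Strichartz inequality is related instead to the isotropic gaussians. These form a null subset of $\cG_n$, and our results do not determine its sharp constant.

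\end{document}
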